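\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\bigskip}
\newcommand{\Rev}{\text{\normalfont\textsc{Rev}}}
\newcommand{\DRev}{\text{\normalfont\textsc{DRev}}}
\newcommand{\Val}{\text{\normalfont\textsc{Val}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Dimension-Free Revenue Maximization\\ for Log-Concave Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When a buyer's values for $k$ goods are correlated, finding an almost optimal selling mechanism may take a number of samples that is exponential in $k$. We prove that the dependence on $k$ disappears when the joint distribution of the values is log-concave. For every $\varepsilon>0$, a mechanism that extracts a $1-\varepsilon$ fraction of the optimal revenue from an additive buyer can be computed in polynomial time, from a number of samples that depends only on $\varepsilon$. Nothing is assumed about the covariance matrix, and the same result holds for deterministic mechanisms. Behind it is a continuity property of prices: bundles $g$ and $g'$ for which
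$$\sqrt{\E\left[(g\cdot X-g'\cdot X)^2\right]}$$
is small relative to the expected value of all the goods may be given the same price, at a loss that is small uniformly in $k$. In particular, it is almost optimal to sort the goods into a bounded number of categories and charge by the amount taken from each. Log-concavity of the marginals alone is not enough.
\end{abstract}

\section{Introduction}

Suppose that a seller has a large number $k$ of songs, and that a buyer values song $i$ at $S+U_i$. Here $S$ is his taste for music, $U_i$ is his taste for that particular song, and all these variables are independent and uniform on $[0,1]$. Selling the whole catalog as one bundle brings in about $9/16$ per song. The seller does better by letting the buyer pick his own songs and charging by their number. This brings in about $7/12$ per song, and no mechanism gets more.

Now suppose that the seller does not know the distribution, and has only the valuations of some past buyers. She can compute the best menu for this sample. But that menu has one entry per past buyer, and a new buyer has other favorites. Unless the sample is exponentially large in $k$, the menu does essentially no better than the single bundle (these claims are proved in Section \ref{s:limits}). The good mechanism is simple, and yet it is not found by treating the sample as if it were the distribution.

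This is a basic obstacle to learning mechanisms by continuity. Let $\Rev(X)$ be the optimal revenue from an additive buyer with a $k$-good random valuation $X$. Hart and Nisan \cite{HN25} proved that $|\sqrt{\Rev(X)}-\sqrt{\Rev(X')}|\le\sqrt{\mathrm{W}(X,X')}$, where $\mathrm{W}$ is the Wasserstein distance. They deduced that a discounted version of the best mechanism for a large enough sample is almost optimal. The number of goods does not appear in their inequality, but it returns in the exponent of the sample size. For arbitrary correlations no method avoids this: see Dughmi, Han, and Nisan \cite{DHN14} for unit demand, and Proposition \ref{p:marginals} below for additive demand. Simple mechanisms fail as well \cite{HN19}.

Most positive results therefore assume that the goods are independent. Then simple mechanisms get a constant fraction of the revenue \cite{BILW14}, and polynomially many samples suffice for bounded values \cite{GW21}. There is a polynomial-time approximation scheme under monotone hazard rates \cite{CH13}, and there are quasi-polynomial schemes in some other cases \cite{KMSSW19}. The closest results for correlated goods assume that the distribution is near a model with a short description. Brustle, Cai, and Daskalakis \cite{BCD20} give sample bounds, which grow with $k$, for Markov random fields and Bayesian networks. Cai and Daskalakis \cite{CD22} remove the dependence on $k$ when the valuation is close, in every coordinate, to a given low-dimensional model. Our example is not of this last kind, since the $U_i$ are as large as $S$.

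We assume instead that $X$ is \emph{log-concave}: the logarithm of its joint density is a concave function. This is a standard condition on multidimensional tastes \cite{CN91}. It holds for a normal distribution with any covariance matrix, conditioned on the nonnegative orthant. It also holds for the uniform distribution on any convex body, and for linear combinations of any number of independent uniform or exponential factors. It allows strong correlations of both signs, and it is not a parametric assumption. Bundling is easily seen to extract at least $1/e$ of the expected total value $\Val(X):=\E[\|X\|_1]$ from such a valuation (see (\ref{eq:bundle})). The question is how to extract almost all of $\Rev(X)$. We know of no earlier approximation scheme for this class, and of no earlier subexponential sample bound.

Our approach is to measure distances between allocations rather than between valuations. An allocation is a vector $g\in[0,1]^k$, where $g_i$ is the probability of getting good $i$. Put
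\[
d_X(g,g'):=\frac{\sqrt{\E\left[(g\cdot X-g'\cdot X)^2\right]}}{\Val(X)}.
\]
Let $\Gamma\subseteq[0,1]^k$ be the set of feasible allocations, a compact set that contains $0$, and let $\Rev_\Gamma(X)$ be the corresponding optimal revenue. The main cases are $\Gamma=[0,1]^k$, which gives $\Rev(X)$, and $\Gamma=\{0,1\}^k$, which gives the deterministic revenue $\DRev(X)$. A \emph{plan} is a nonempty compact subset of $\Gamma$. A \emph{tariff} is a finite list of plans with a price for each; a buyer who pays for a plan takes whichever allocation in it he likes. A finite list of plans is a \emph{$\gamma$-fine cover} if their union is $\Gamma$ and each has $d_X$-diameter at most $\gamma$.

The central theorem says that \emph{every} fine cover can be priced almost optimally.

\begin{theorema}\label{th:A}
For every $0<\varepsilon<1$ there is $\gamma=\gamma(\varepsilon)>0$ with the following property. For every $k$, every log-concave $k$-good random valuation $X$, every $\Gamma$, and every $\gamma$-fine cover of $\Gamma$, there are nonnegative prices for the plans of the cover such that the resulting tariff has revenue at least
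\[
\Rev_\Gamma(X)-\varepsilon\,\Val(X).
\]
\end{theorema}

Two bundles in the same plan have almost the same value to a typical buyer. The difficulty is that a buyer who chooses among exponentially many bundles is not typical for the one that he chooses. In the example, any two sets of $k/2$ songs are at distance $O(1/\sqrt{k})$, and yet each buyer's best such set is worth about $k/4$ more to him than his worst. We show in Section \ref{s:approx} that the gain from choosing can be predicted from the plan, so that the seller can charge for it.

A fine cover is easy to find. Draw a bounded number of buyers, and put two bundles in the same plan when each of these buyers values them about equally. Only a bounded number of prices then remain to be learned, and we obtain:

\begin{theorema}\label{th:B}
For every $0<\varepsilon<1$ there are an integer $n(\varepsilon)$ and an algorithm with the following property. For every $k$ and every log-concave $k$-good random valuation $X$, the algorithm receives $n(\varepsilon)$ independent samples of $X$, and nothing else, and outputs a tariff whose revenue is at least
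\[
(1-\varepsilon)\,\Rev(X)
\]
in expectation over the samples.\footnote{No output has revenue above $\Rev(X)$, so Markov's inequality turns this into a guarantee with high probability. Running times count arithmetic operations, including comparisons and rounding.} The algorithm runs in time $f(\varepsilon)\,k^{O(1)}$ for some function $f$, and the buyer's best choice can be computed within the same time. The same holds for deterministic tariffs and $\DRev(X)$, with time $f(\varepsilon)\,k^{f(\varepsilon)}$.
\end{theorema}

The output is exactly incentive compatible and individually rational, and the values need not be bounded. The dependence on $\varepsilon$ is very poor: our proof gives $n(\varepsilon)\le\exp\exp\exp(O(\varepsilon^{-4}))$. The content of the theorem is that the bound does not involve $k$.

Another choice of cover tells us what almost optimal prices look like.

\begin{theorema}\label{th:C}
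For every $0<\varepsilon<1$ there is an integer $C(\varepsilon)$ with the following property. For every $k$ and every log-concave $k$-good random valuation $X$, the goods can be partitioned into at most $C(\varepsilon)$ categories so that a revenue of at least $(1-\varepsilon)\Rev(X)$ is obtained by charging for each allocation $g$ a price that depends only on the totals
\[
\sum_{i\in K}\E[X_i]\,g_i,\qquad K\text{ a category}.
\]
The same holds for deterministic allocations and $\DRev(X)$.
\end{theorema}

When the goods have equal means, the seller thus needs only to count how many goods are taken from each category. With one category this is ``bundle-size pricing,'' which Chu, Leslie, and Sorensen \cite{CLS11} found to be close to optimal in numerical experiments. Its behavior for large $k$ is analyzed in \cite{AAR21}. The idea that a seller of many goods can use the law of large numbers goes back to Armstrong \cite{Arm99}, who also treats some correlated tastes, and to Bakos and Brynjolfsson \cite{BB99}. The use of quotas to elicit many private values at once appears in Jackson and Sonnenschein \cite{JS07}. Theorem \ref{th:C} requires no independence or factor structure, holds for every $k$, and compares with the best of all mechanisms.

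Two examples in Section \ref{s:limits} delimit these results. Plans cannot be replaced by ordinary menu entries, and joint log-concavity cannot be replaced by log-concavity of each value separately. In Section \ref{s:other} we extend Theorem \ref{th:A} to production costs, and derive from this the form of an almost optimal auction for several buyers.

\section{The Basic Model\label{s:model}}

We use the model of \cite{HN25}. A \emph{$k$-good random valuation} is a random vector $X$ in $\R^k_+$. A \emph{mechanism} $\mu=(q,s)$ is a pair of Borel functions, an allocation $q:\R^k_+\to\Gamma$ and a payment $s:\R^k_+\to\R_+$. The buyer's payoff $b(x):=q(x)\cdot x-s(x)$ must satisfy $b(x)\ge0$ (IR) and $b(x)\ge q(x')\cdot x-s(x')$ (IC) for all $x,x'$. The revenue is $R(\mu;X):=\E[s(X)]$, and $\Rev_\Gamma(X)$ is its supremum over all mechanisms. By IR we have $\Rev_\Gamma(X)\le\Val(X)$.

A tariff with plans $G_1,\dots,G_N$ and prices $p=(p_1,\dots,p_N)$ always includes the outside option $G_0=\{0\}$ at the price $p_0=0$. The value of plan $j$ is
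\[
V_j(x):=\max_{g\in G_j}g\cdot x .
\]
The buyer selects a plan that maximizes $V_j(x)-p_j$, and then a best allocation in it. Ties go to the highest price, then to the lowest index, and then to the lexicographically first allocation. This defines a mechanism, whose revenue we denote by $R(p;X)$. An infinite price means that the plan is withdrawn.

A random vector is \emph{log-concave} if it is constant, or if it has a density $e^{\phi}$ on some affine subspace, where $\phi$ is concave with values in $[-\infty,\infty)$. We need three known facts.

\begin{itemize}
\item[(F1)] Linear images of log-concave random vectors are log-concave \cite{Pre73}.

\item[(F2)] A nonnegative log-concave random variable $\xi$ satisfies $\E[\xi^2]\le2(\E\xi)^2$, $\E[\xi^4]\le24(\E\xi)^4$, and $\PP[\xi\ge\E\xi]\ge1/e$, and all its moments are finite. These are consequences of its increasing hazard rate \cite{BMP63}.

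\item[(F3)] There is a universal constant $\kappa$ with the following property. Let $Z$ be a log-concave random vector in a Euclidean space, whose covariance operator $C$ satisfies $\tr(C^2)\le\alpha^4$ for some $\alpha>0$. Then every $1$-Lipschitz function $f$ satisfies
\[
\E\left[\exp\left(\frac{|f(Z)-\E f(Z)|}{\kappa\alpha}\right)\right]\le2 .
\]
\end{itemize}

Fact (F3) is the deep one. It combines the theorem of Lee and Vempala \cite{LV24}, that the inverse Cheeger constant of $Z$ is $O(\tr(C^2)^{1/4})$, with the standard passage from isoperimetry to exponential concentration \cite{GM83}.

From now on $X$ is log-concave unless stated otherwise, and no good is worthless with probability one. By (F1) and (F2), the bundle of all goods sells at the price $\Val(X)$ with probability at least $1/e$. Hence
\begin{equation}\label{eq:bundle}
\Val(X)/e\le\DRev(X)\le\Rev(X)\le\Val(X).
\end{equation}

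In Sections \ref{s:approx}--\ref{s:categories} we choose the unit of money so that $\Val(X)=1$. The weights $w_i:=\E[X_i]$ then sum to $1$, and we equip $\R^k$ with the scalar product and norm
\[
\ip{y}{z}:=\sum_{i=1}^k w_iy_iz_i,\qquad |y|:=\sqrt{\ip{y}{y}} .
\]
Orthogonality, covariance, and Lipschitz constants refer to this scalar product. Let $Y_i:=X_i/w_i$. Then $Y$ is log-concave, $g\cdot X=\ip{g}{Y}$ for all $g$, and $|h|\le1$ for all $h\in[-1,1]^k$. By (F2) and Jensen's inequality,
\begin{equation}\label{eq:moments}
\E|Y|^2\le2\qquad\text{and}\qquad\E|Y|^4\le\sum_iw_i\E[Y_i^4]\le24 .
\end{equation}
Finally, let $\Sigma$ be the second-moment operator, $\Sigma h:=\E[\ip{h}{Y}Y]$. It is self-adjoint and positive semidefinite, and
\begin{equation}\label{eq:Sigma}
\tr\Sigma\le2,\qquad d_X(g,g')^2=\ip{\Sigma(g-g')}{g-g'} .
\end{equation}

\section{Price Approximation\label{s:approx}}

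This section proves Theorem \ref{th:A}. The first lemma says that it is enough to find an almost optimal choice for the buyer under which he pays a lot. It is the discounting argument of \cite{HN25}, which goes back to \cite{BBHM08}, where it is credited to Nisan.

\begin{lemma}\label{l:discount}
Fix a tariff. Let $J$ be a random plan with a finite price, jointly distributed with an arbitrary random valuation $X$, and let
\[
\rho:=\max_{j\ge0}\,(V_j(X)-p_j)-(V_J(X)-p_J)
\]
be its \emph{regret}. Then, for every $0<\eta<1$,
\[
R((1-\eta)p;X)\ge(1-\eta)\left(\E[p_J]-\frac{\E[\rho]}{\eta}\right).
\]
\end{lemma}

\begin{proof}
Let $J'$ be the plan chosen at the discounted prices. Then
\begin{align*}
V_{J'}(X)-(1-\eta)p_{J'}&\ge V_J(X)-(1-\eta)p_J,\\
V_J(X)-p_J+\rho&\ge V_{J'}(X)-p_{J'} .
\end{align*}
Their sum gives $p_{J'}\ge p_J-\rho/\eta$. Multiply by $1-\eta$ and take expectations.
\end{proof}

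Next we split $Y$ into a low-dimensional part, a small part, and a concentrated part. The concentration must be strong compared with the dimension of the first part. This is arranged by a pigeonhole argument over scales, as in the strong forms of the regularity lemma (see \cite{Tao07}). Fix
\[
0<\delta\le\delta_0:=\min\left\{\frac1{100},\frac1{12\kappa}\right\},
\]
and put
\begin{equation}\label{eq:gamma}
r:=\lceil2/\delta^2\rceil,\qquad\tau_\ell:=\delta^{16^\ell}\ \ (\ell=0,\dots,r),\qquad\gamma:=\sqrt{\tau_r}.
\end{equation}

\begin{lemma}\label{l:split}
There are an orthogonal projection $P$, of some rank $d\ge0$, and a decomposition $Y=\Theta+M+Z$ with $\Theta=PY$, such that:
\begin{itemize}
\item[(i)] $\E|M|\le\delta$;
\item[(ii)] $|P(g-g')|\le\delta^2$ whenever $d_X(g,g')\le\gamma$;
\item[(iii)] every nonempty family $\mathcal F$ of at most $(3/\delta^2)^{2d}$ functions on $\R^k$, each of them $2$-Lipschitz, satisfies
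\[
\E\left[\max_{f\in\mathcal F}|f(Z)-\E f(Z)|\right]\le\delta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The eigenvalues of $\Sigma$ sum to at most $2$. So there is $\ell\in\{0,\dots,r-1\}$ such that those in $(\tau_{\ell+1},\tau_\ell]$ sum to at most $\delta^2$. Write $\tau:=\tau_\ell$; thus $\tau\le\delta$ and $\tau_{\ell+1}=\tau^{16}$. Let $\Theta$, $M$, and $Z$ be the orthogonal projections of $Y$ on the spans of the eigenvectors with eigenvalues in $(\tau,\infty)$, $(\tau^{16},\tau]$, and $[0,\tau^{16}]$, respectively. Let $P$ be the first of these projections. Its rank satisfies $d\le2/\tau$.

We have $\E|M|^2\le\delta^2$, which gives (i). If $d_X(g,g')\le\gamma$, then (\ref{eq:Sigma}) yields
\[
\tau|P(g-g')|^2\le\gamma^2\le\tau^{16}\le\tau\delta^4,
\]
which gives (ii).

By (F1), $Z$ is log-concave. Its covariance operator $C$ is dominated by its second-moment operator, and so has norm at most $\tau^{16}$ and trace at most $2$. Thus (F3) applies with $\alpha=2^{1/4}\tau^4$. Let $\Delta$ be the maximum in (iii). By Jensen's inequality, and bounding a maximum by a sum,
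\[
\exp\left(\frac{\E\Delta}{2\kappa\alpha}\right)\le\sum_{f\in\mathcal F}\E\left[\exp\left(\frac{|f(Z)-\E f(Z)|}{2\kappa\alpha}\right)\right]\le2|\mathcal F| .
\]
Since $\ln(3/\delta^2)\le1/\delta$, we have $\ln(2|\mathcal F|)\le1+2d/\delta\le5/(\tau\delta)$. Therefore
\[
\E\Delta\le\frac{10\kappa\alpha}{\tau\delta}\le\frac{12\kappa\tau^3}{\delta}\le12\kappa\delta^2\le\delta ,
\]
which gives (iii).
\end{proof}

The three parts are in general dependent. No independence will be needed, because the estimate (iii) is uniform over $\mathcal F$. We can now construct the prices.

\begin{proposition}\label{p:prices}
Let $\gamma$ be given by (\ref{eq:gamma}). For every $\gamma$-fine cover of $\Gamma$ and every mechanism $\mu$, there are nonnegative prices for the plans of the cover that yield revenue at least $R(\mu;X)-9\sqrt\delta$.
\end{proposition}

\begin{proof}
Take $P$ and $Y=\Theta+M+Z$ from Lemma \ref{l:split}.

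\emph{Step 1: Discretization.} Let $\Lambda_0$ be a subset of the unit ball of the range of $P$ such that every point of this ball is within $\delta^2$ of $\Lambda_0$. By the usual volume bound we may take $|\Lambda_0|\le(3/\delta^2)^d$.

For each plan of the cover, pick an allocation $g$ in it, and assign the plan to a point of $\Lambda_0$ within $\delta^2$ of $Pg$. Merge the plans that are assigned to the same point. It suffices to price the merged plans, since giving each original plan the price of its merged plan leads to the same payments. Call the merged plans $G_1,\dots,G_N$. Then $N\le(3/\delta^2)^d$, and Lemma \ref{l:split}(ii) gives
\begin{equation}\label{eq:diam}
|P(g-g')|\le4\delta^2\qquad\text{for all }j\text{ and all }g,g'\in G_j .
\end{equation}

Let $\Lambda:=\delta^{-1}\Lambda_0$, and let $\hat\Theta$ be a point of $\Lambda$ nearest to $\Theta$. Then
\[
|\Theta-\hat\Theta|\le\delta+\max\{|\Theta|-1/\delta,0\}\le\delta+\delta|\Theta|^2/4,
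\]
and so $\E|\Theta-\hat\Theta|\le2\delta$ by (\ref{eq:moments}).

\emph{Step 2: The prices.} Let $\mu=(q,s)$. For $y\in\R^k$ and $j=1,\dots,N$, put
\[
u(y):=\sup_{x\in\R^k_+}\left(\ip{q(x)}{y}-s(x)\right),\qquad v_j(y):=\max_{g\in G_j}\ip{g}{y},\qquad f_j:=v_j-u .
\]
The functions $u$ and $v_j$ are finite and $1$-Lipschitz, so $f_j$ is $2$-Lipschitz. We have $v_j(Y)=V_j(X)$. By IC and IR we have $u(Y)=b(X)\ge0$, and
\begin{equation}\label{eq:subgradient}
u(y)\ge u(Y)+\ip{q(X)}{y-Y}\qquad\text{for all }y\in\R^k .
\end{equation}
Thus $f_j(Y)$ is the price at which the buyer is indifferent between plan $j$ and the mechanism $\mu$. Define the numbers
\begin{equation}\label{eq:prices}
F_j(\theta):=\E[f_j(\theta+Z)]\qquad\text{and}\qquad p_j:=\max\Big\{0,\ \max_{\theta\in\Lambda}F_j(\theta)\Big\},
\end{equation}
and the random variable
\[
\Delta:=\max_{1\le j\le N}\ \max_{\theta\in\Lambda}\,|f_j(\theta+Z)-F_j(\theta)| .
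\]
There are at most $(3/\delta^2)^{2d}$ pairs $(j,\theta)$, so $\E\Delta\le\delta$ by Lemma \ref{l:split}(iii).

\emph{Step 3: No plan is too cheap.} Let $A:=\Delta+2|M|+2|\Theta-\hat\Theta|$, so that $\E A\le7\delta$. For every $j\ge1$,
\begin{equation}\label{eq:lower}
p_j\ge F_j(\hat\Theta)\ge f_j(\hat\Theta+Z)-\Delta\ge f_j(Y)-A .
\end{equation}

\emph{Step 4: The buyer's own plan is not too expensive.} Let $J\ge1$ be the first index with $q(X)\in G_J$. Then
\begin{equation}\label{eq:own}
f_J(Y)\ge\ip{q(X)}{Y}-u(Y)=s(X)\ge0 .
\end{equation}
Fix a realization of $X$ and a point $\theta\in\Lambda$, and let $g\in G_J$ attain the maximum in $v_J(\theta+Z)$. Since $\theta+Z-Y=\theta-\Theta-M$, we have
\begin{align*}
v_J(\theta+Z)-v_J(Y)&\le\ip{g}{\theta-\Theta-M},\\
u(\theta+Z)-u(Y)&\ge\ip{q(X)}{\theta-\Theta-M},
\end{align*}
the second inequality by (\ref{eq:subgradient}). Subtract the second from the first. The vector $\theta-\Theta$ is in the range of $P$, both $g$ and $q(X)$ belong to $G_J$, and $|g-q(X)|\le1$. So (\ref{eq:diam}) gives
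\[
f_J(\theta+Z)-f_J(Y)\le4\delta^2\left(1/\delta+|\Theta|\right)+|M| .
\]
Let $B:=\Delta+4\delta+4\delta^2|\Theta|+|M|$, so that $\E B\le7\delta$. We have shown that $F_J(\theta)\le f_J(Y)+B$ for every $\theta\in\Lambda$. Together with (\ref{eq:own}), this yields
\begin{equation}\label{eq:upper}
p_J\le f_J(Y)+B .
\end{equation}

\emph{Step 5: Discounting.} By (\ref{eq:lower}), every plan gives the buyer a payoff of at most $u(Y)+A$. So does the outside option, because $u(Y)\ge0$. By (\ref{eq:upper}), plan $J$ gives him at least $u(Y)-B$. The expected regret of $J$ is thus at most $14\delta$. By (\ref{eq:lower}) and (\ref{eq:own}) we also have $\E[p_J]\ge R(\mu;X)-7\delta$. Apply Lemma \ref{l:discount} with $\eta=4\sqrt\delta$, and use $R(\mu;X)\le1$ and $\delta\le1/100$:
\[
R((1-\eta)p;X)\ge R(\mu;X)-\eta-7\delta-\frac{14\delta}{\eta}\ge R(\mu;X)-9\sqrt\delta .
\]
The prices $(1-\eta)p$ are therefore as required.
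\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
Apply Proposition \ref{p:prices}, with $\delta=\min\{\delta_0,(\varepsilon/10)^2\}$, to a mechanism whose revenue is at least $\Rev_\Gamma(X)-\varepsilon/10$.
\end{proof}

\noindent\textbf{Remarks.} \emph{(a)} The proof gives $1/\gamma(\varepsilon)\le\exp\exp(O(\varepsilon^{-4}))$. The recent proof of the Kannan--Lov\'asz--Simonovits conjecture \cite{BKL26} strengthens (F3), but using it in our argument would improve only the constant in this bound.

\emph{(b)} The theorem tolerates errors in the model. The tariffs on a fixed cover form a class that is closed under rescaling. By \cite{HN25}, replacing $X$ with an arbitrary valuation $X'$ therefore changes the square root of the best revenue in this class by at most $\sqrt{\mathrm{W}(X,X')}$, and the same is true of $\sqrt{\Rev_\Gamma}$. So the cover remains almost optimal for every valuation that is close to $X$, whether or not it is log-concave.

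\section{Learning from Samples\label{s:learning}}

We now prove Theorem \ref{th:B}. Let $x^1,\dots,x^T$ be independent samples of $X$, which we call the \emph{panel}, and let $L$ be a positive integer. For each $t$ define an integer vector $a^t$ by
\[
a^t_i:=\left\lfloor kL\,x^t_i/\|x^t\|_1\right\rfloor
\]
(and $a^t:=0$ if $x^t=0$). The \emph{panel cover} consists of the nonempty sets among
\[
G_z:=\{g\in\Gamma:\ kz_t\le a^t\cdot g\le k(z_t+1)\text{ for all }t\},\qquad z\in\{0,\dots,L-1\}^T .
\]
These sets cover $\Gamma$, because $0\le a^t\cdot g\le kL$.

\begin{lemma}\label{l:panel}
Let $T=L^2$. The panel cover is $\gamma$-fine with probability at least $1-13/(L\gamma^2)$.
\end{lemma}

\begin{proof}
Let $y^t_i:=x^t_i/w_i$, and let $\hat\Sigma h:=T^{-1}\sum_t\ip{h}{y^t}y^t$. The operator $\hat\Sigma$ is an average of $T$ independent operators with mean $\Sigma$, and the $t$th of them has Hilbert--Schmidt norm $|y^t|^2$. By (\ref{eq:moments}), the Hilbert--Schmidt norm $D$ of $\hat\Sigma-\Sigma$ satisfies $\E[D^2]\le24/T$. Hence $\E D\le5/L$.

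Let $g,g'$ belong to the same plan, and put $h:=g-g'$. Then $|a^t\cdot h|\le k$, and the rounding in the definition of $a^t$ changes this scalar product by at most $k$. So $|x^t\cdot h|\le2\|x^t\|_1/L$. Since $|h|\le1$,
\[
d_X(g,g')^2\le\ip{\hat\Sigma h}{h}+D=\frac1T\sum_t(x^t\cdot h)^2+D\le\frac4{L^2T}\sum_t\|x^t\|_1^2+D .
\]
The last expression does not depend on $g$ and $g'$. Since $\E\|X\|_1^2\le2$ by (F2), its expectation is at most $8/L^2+5/L\le13/L$. The result follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
Let $1/\varepsilon\ge2$ be an integer. We show that, for every $\Gamma$, the following algorithm has expected revenue at least $\Rev_\Gamma(X)-12\varepsilon\,\Val(X)$. By (\ref{eq:bundle}), the revenue guarantees of the theorem then follow by taking $\varepsilon$ smaller by a constant factor. Put $\gamma:=\gamma(\varepsilon)$, $L:=\lceil13/(\varepsilon\gamma^2)\rceil$, $T:=L^2$, and $H:=(2\varepsilon^{-3}+2)^{L^T}$.

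\begin{enumerate}
\item Draw a panel of $T$ samples. Form the panel cover, and compute $\hat V:=T^{-1}\sum_t\|x^t\|_1$.
\item Consider all the price vectors for this cover with entries in
\[
\{(1-\varepsilon)\,\varepsilon^2\hat V\ell:\ \ell=0,1,\dots,2\varepsilon^{-3}\}\cup\{\infty\}.
\]
There are at most $H$ of these \emph{candidates}.
\item Draw $n':=\lceil5\varepsilon^{-4}\ln(2H)\rceil$ further samples, and output a candidate with the highest average payment on them.
\end{enumerate}

The algorithm does not depend on the unit of money, so we may take $\Val(X)=1$ in the analysis. Call the panel \emph{good} if its cover is $\gamma$-fine and $1/2\le\hat V\le3/2$. The first condition fails with probability at most $\varepsilon$, by Lemma \ref{l:panel}. The second fails with probability at most $4/T\le\varepsilon$, by Chebyshev's inequality. Fix a good panel.

Theorem \ref{th:A} gives prices $p\ge0$ with $R(p;X)\ge\Rev_\Gamma(X)-\varepsilon$. Obtain $p'$ by withdrawing the plans with $p_j>1/\varepsilon$ and rounding the other prices down to multiples of $\varepsilon^2\hat V$. Then $(1-\varepsilon)p'$ is a candidate. Let $J$ be the buyer's choice under $p$ if this plan has not been withdrawn, and his choice under $p'$ otherwise. The regret of $J$ under $p'$ is at most $2\varepsilon^2$. A withdrawn plan was bought only when $\|X\|_1>1/\varepsilon$, and so
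\[
\E[p'_J]\ge R(p;X)-2\varepsilon^2-\E\left[\|X\|_1\mathbf 1_{\|X\|_1>1/\varepsilon}\right]\ge R(p;X)-2\varepsilon^2-2\varepsilon .
\]
By Lemma \ref{l:discount} with $\eta=\varepsilon$, the candidate $(1-\varepsilon)p'$ has revenue at least $R(p;X)-7\varepsilon\ge\Rev_\Gamma(X)-8\varepsilon$.

Under every candidate the payment lies in $[0,3/\varepsilon]$. By Hoeffding's maximal inequality, the largest gap between the average payment and the true revenue of a candidate has expectation at most $(3/\varepsilon)\sqrt{\ln(2H)/(2n')}\le\varepsilon$. Given a good panel, the output thus has expected revenue at least $\Rev_\Gamma(X)-10\varepsilon$. Revenue is never negative and $\Rev_\Gamma(X)\le1$, so the other panels cost at most $2\varepsilon$ more.

The number of samples $T+n'$, the number of plans, and the number of candidates are all bounded in terms of $\varepsilon$. It remains to decide whether a set $G_z$ is empty, and to maximize $g\cdot x$ over it for a given $x$. For $\Gamma=[0,1]^k$ this is a linear program whose constraint matrix has integer entries of absolute value at most $kL$. It can be solved with a number of operations that is polynomial in $k$, $T$, and $\log L$ \cite{Tar86}. For $\Gamma=\{0,1\}^k$, use dynamic programming over the goods, keeping a best partial bundle for each of the at most $(kL+1)^T$ values of $(a^t\cdot g)_{t\le T}$. The same computations give the buyer's best choice.
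\end{proof}

\section{Pricing by Categories\label{s:categories}}

Theorem \ref{th:C} comes from grouping together the goods that have similar coordinates in the leading eigenvectors of $\Sigma$.

\bigskip

\begin{proof}[Proof of Theorem \ref{th:C}]
Let $\gamma:=\gamma(\varepsilon/e)$ and $\beta:=\gamma/6$. Let $\varphi^1,\dots,\varphi^d$ be orthonormal eigenvectors for the eigenvalues of $\Sigma$ that exceed $\gamma^2/2$. By (\ref{eq:Sigma}), $d\le4/\gamma^2$ and
\begin{equation}\label{eq:top}
\ip{\Sigma h}{h}\le\gamma^2/2+2\max_{t\le d}\ip{h}{\varphi^t}^2\qquad\text{for all }h\in[-1,1]^k .
\end{equation}
Obtain $\psi^t$ from $\varphi^t$ by replacing the coordinates of absolute value above $1/\beta$ with $0$, and rounding the others toward $0$ to multiples of $\beta$. Then
\[
\sum_iw_i|\varphi^t_i-\psi^t_i|\le\beta+\beta|\varphi^t|^2=2\beta\qquad\text{and}\qquad\sum_iw_i|\psi^t_i|\le1 .
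\]
Put goods $i$ and $i'$ in the same category if $\psi^t_i=\psi^t_{i'}$ for all $t$. There are at most $(2/\beta^2+1)^d$ categories.

The \emph{share} of category $K$ in the allocation $g$ is $\sum_{i\in K}w_ig_i/\sum_{i\in K}w_i$. Divide $[0,1]$ into $\lceil1/\beta\rceil$ closed intervals of equal length, and form a plan by prescribing one interval for the share of each category (omitting empty plans). Let $h$ be the difference of two allocations in the same plan. Since $\psi^t$ is constant on each category, $|\ip{h}{\psi^t}|\le\beta$. Therefore $|\ip{h}{\varphi^t}|\le3\beta=\gamma/2$, and the cover is $\gamma$-fine by (\ref{eq:top}).

Theorem \ref{th:A} and (\ref{eq:bundle}) now give a tariff with the required revenue, for $\Gamma=[0,1]^k$ and for $\Gamma=\{0,1\}^k$. The price of $g$ is the lowest price of a plan that contains it, and this depends only on the shares.
\end{proof}

\noindent\textbf{Remark.} Suppose that the goods have equal means, equal variances, and equal pairwise covariances. Then $\Sigma$ has $\mathbf 1=(1,\dots,1)$ as an eigenvector, and on the orthogonal complement it is a scalar, which is at most $2/(k-1)$. So each of the plans $\{g\in[0,1]^k:j-1\le\sum_ig_i\le j\}$, for $j=1,\dots,k$, has squared diameter at most $2/k^2+2/(k-1)$. Such a plan is worth the same as the right to pick any $j$ goods. By Theorem \ref{th:A}, plain bundle-size pricing therefore extracts $(1-o(1))\Rev(X)$ as $k\to\infty$, uniformly over all these log-concave valuations.

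\section{Menus and Marginals\label{s:limits}}

We return to the opening example, $X^\circ:=S\mathbf 1+U$, where $S$ is uniform on $[0,1]$ and $U$ is independent of $S$ and uniform on $[0,1]^k$. It is log-concave by (F1). The first proposition shows that every menu of subexponential size loses at least about $1/28$ of its revenue. This applies in particular to the menu obtained by solving the linear program for a subexponential sample, with or without a discount.

\begin{proposition}\label{p:menus}
As $k\to\infty$,
\[
(7/12-o(1))\,k\le\DRev(X^\circ)\le\Rev(X^\circ)\le7k/12,
\]
while every mechanism with $e^{o(k)}$ menu entries has revenue at most $(9/16+o(1))k$.
\end{proposition}

\begin{proof}
Fix a mechanism and $z\in[0,1]^k$. The function $t\mapsto b(t\mathbf 1+z)$ is nonnegative, convex, and Lipschitz, with derivative $\sum_iq_i(t\mathbf 1+z)$ almost everywhere. Integration by parts gives $\E[b(S\mathbf 1+z)]\ge\E[(1-S)\sum_iq_i(S\mathbf 1+z)]$, and hence
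\begin{equation}\label{eq:virtual}
\E[s(S\mathbf 1+z)]\le\sum_i\E[\max\{2S-1+z_i,0\}]=\sum_i\frac{(1+z_i)^2}4 .
\end{equation}
Averaging over $z=U$ gives $\Rev(X^\circ)\le7k/12$.

Next, charge $k(t-t^2/4)$ for any $tk$ goods. By the Glivenko--Cantelli theorem, the value of the best $tk$ goods, divided by $k$, almost surely approaches $St+t-t^2/2$ uniformly in $t$. The limiting payoff $St-t^2/4$ has the unique maximizer $t=\min\{2S,1\}$. So the revenue per good converges to $\int_0^{1/2}(2t-t^2)\,dt+3/8=7/12$.

Finally, let $\mu$ have $n$ menu entries. View them as a tariff whose plans are singletons, and offer it to $X':=(S+1/2)\mathbf 1$. Let $J$ be the entry that $X^\circ$ gets in $\mu$. Its regret for $X'$ is at most $\max_gg\cdot(U-\mathbf 1/2)-\min_gg\cdot(U-\mathbf 1/2)$, where $g$ ranges over the $n$ allocations and $0$. By Hoeffding's maximal inequality, this has expectation at most $\sqrt{2k\ln(n+1)}=o(k)$. By (\ref{eq:virtual}), $\Rev(X')\le9k/16$. Lemma \ref{l:discount} thus gives $R(\mu;X^\circ)\le9k/(16(1-\eta))+o(k)$ for every fixed $0<\eta<1$.
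\end{proof}

The second proposition shows that Theorem \ref{th:B} fails if only the marginals are log-concave, even with unlimited computation. As in \cite{DHN14}, the construction hides an exponentially long random list of types.

\begin{proposition}\label{p:marginals}
There is $c>0$ such that the following holds for all large even $k$. For every algorithm that outputs a mechanism from at most $e^{ck}$ samples, there is a valuation $X$, with the same one-dimensional marginals as $X^\circ$, on which its expected revenue is at most $0.92\,\DRev(X)$.
\end{proposition}

\begin{proof}
Let $c:=10^{-6}$. Draw a list $z^1,\dots,z^H$ of $H:=\lceil e^{2ck}\rceil$ independent uniform points of $[0,1)^k$. Given the list, let $X:=S\mathbf 1+U$, where $S$ is uniform on $[0,1]$ and $U$ is as follows. If $S\ge1/4$, then $U$ is a fresh uniform point of the cube. If $S<1/4$, then $U=(z^I+\xi\mathbf 1)\bmod1$, where the index $I$ and the number $\xi\in[0,1]$ are independent and uniform. For every list, each $U_i$ is uniform conditionally on $S$. So the marginals are those of $X^\circ$.

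We average over the list. With probability $1-o(1)$, the buyer's index $I$ differs from the indices of all the samples. Conditionally on this event, his valuation is independent of the samples and distributed as $X^\circ$. He never pays more than $2k$. By Proposition \ref{p:menus}, the algorithm's average revenue is thus at most $(7/12+o(1))k$.

A seller who knows the list can use the following deterministic menu. She offers the bundle of all goods for $0.75k$. She also offers, for $0.37k$, every set that consists of the $k/2$ largest coordinates of some vector $(z^j+\xi\mathbf 1)\bmod1$. These sets are intervals in the cyclic order of the coordinates of $z^j$, so there are at most $kH$ of them.

If $S<1/4$, then the buyer's best $k/2$ goods are on offer. With probability $1-o(1)$ they are worth at least $(3/8-o(1))k>0.37k$, and then he buys something and pays at least $0.37k$. If $S>0.27$, then $U$ is independent of the list. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ the sum of the $U_i$ is at most $0.252k$ on every offered half and at least $0.498k$ in total. His payoff from any half is then at most $(S/2-0.118)k$. His payoff from the whole bundle is at least $(S-0.252)k$, which is larger and positive, so he pays $0.75k$.

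The average revenue of this menu is therefore at least $(0.25\cdot0.37+0.73\cdot0.75-o(1))k=(0.64-o(1))k$. Since $7/12<0.92\cdot0.64$, some list has the required property.
\end{proof}

\section{Costs and Several Buyers\label{s:other}}

Let $c:\Gamma\to\R_+$ be a bounded, lower semicontinuous cost function with $c(0)=0$. In a \emph{cost-plus tariff}, the buyer pays a \emph{fee} $p_j\in\R$ for plan $j$, and in addition pays $c(g)$ for the allocation $g\in G_j$ that he takes. The seller's profit is the fee.

\begin{proposition}\label{p:cost}
Let $X$ be log-concave, and fix a $\gamma(\varepsilon)$-fine cover of $\Gamma$. For every such $c$ and every mechanism $(q,s)$, some cost-plus tariff on this cover has an expected fee of at least
\[
\E[s(X)-c(q(X))]-\varepsilon\,\Val(X).
\]
\end{proposition}

\begin{proof}
Repeat the proof of Proposition \ref{p:prices} with $v_j(y):=\max_{g\in G_j}(\ip{g}{y}-c(g))$, and with $p_j:=\max_{\theta\in\Lambda}F_j(\theta)$ in (\ref{eq:prices}). The function $v_j$ is still $1$-Lipschitz, so (\ref{eq:lower}) holds. In Step 4 the term $c(g)$ cancels in the bound on $v_J(\theta+Z)-v_J(Y)$, so (\ref{eq:upper}) holds. The sign of $f_J(Y)$ no longer matters there, since $p_j$ is not truncated at $0$. Inequality (\ref{eq:own}) becomes $f_J(Y)\ge s(X)-c(q(X))$. Lemma \ref{l:discount} holds for arbitrary plan values, so Step 5 applies, with the discount taken on the fees only.
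\end{proof}

Costs can stand in for the competition among buyers. We use this to reduce an auction to single-buyer problems, in the spirit of \cite{AFHHM12}. Let there be $m$ buyers with independent log-concave valuations $X^1,\dots,X^m$, and one unit of each good. Let $\Rev(X^1,\dots,X^m)$ be the optimal revenue of Bayesian incentive compatible and interim individually rational auctions.

Fix a cover of $[0,1]^k$ for each buyer. A \emph{contest auction} works as follows. Each buyer is privately offered a cost-plus tariff on his cover, with a separable cost $\sum_ic_i(g_i)$. His tariff is drawn from a finite list, independently of everything else. He selects a plan and a vector $g$ in it, and pays $\alpha$ times the tariff's charge, where $0<\alpha\le1$ is fixed. The coordinate $g_i$ is his \emph{bid} for good $i$. Each good is then assigned by a lottery that depends only on the bids for that good. The goods are thus sold in separate all-pay contests, linked only by the plans and their fees.

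\begin{theorem}\label{th:auction}
Suppose that each buyer's cover is $\gamma(\varepsilon)$-fine for his valuation. Then some contest auction has a Bayes--Nash equilibrium with revenue at least
\[
\Rev(X^1,\dots,X^m)-2\varepsilon\sum_{a=1}^m\Val(X^a).
\]
\end{theorem}

By (\ref{eq:bundle}), the loss is at most a fraction $2em\varepsilon$ of the optimal revenue.

\bigskip

\begin{proof}
Fix an almost optimal auction. Let $(q^a,s^a)$ be the interim allocation and payment of buyer $a$. We may assume that $s^a\ge0$, since subtracting $s^a(0)\le0$ from all his payments preserves IC and IR. So $(q^a,s^a)$ is a single-buyer mechanism; let $R_a$ be its revenue. Fix an integer $L$ and $0<\zeta<1$.

\emph{The tariffs.} We claim that buyer $a$ can be given a random tariff under which his optimal choice $g^a$ and his expected charge $r$ satisfy
\begin{equation}\label{eq:target}
r\ge R_a-\varepsilon\Val(X^a)-\zeta\qquad\text{and}\qquad t_{i\ell}\le t^*_{i\ell}+\zeta
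\end{equation}
for all $i$ and $\ell=0,\dots,L-1$, where $t_{i\ell}:=\PP[g^a_i>\ell/L]$ and $t^*_{i\ell}:=\PP[q^a_i(X^a)>\ell/L]$. The achievable pairs $(r,t)$ form a convex set. If none of them satisfies (\ref{eq:target}), then the separation theorem gives a nonzero vector $(\nu,\lambda)\ge0$ such that all of them satisfy
\[
\nu r-\lambda\cdot t\le\nu\left(R_a-\varepsilon\Val(X^a)-\zeta\right)-\lambda\cdot t^*-\zeta\|\lambda\|_1 .
\]
The case $\nu=0$ is impossible, because high fees make $t$ arbitrarily small. So we may take $\nu=1$. This contradicts Proposition \ref{p:cost} for the cost $c(g)=\sum_{i,\ell}\lambda_{i\ell}\mathbf 1_{g_i>\ell/L}$, under which the expected fee is $r-\lambda\cdot t$. The claim follows.

\emph{The lotteries.} Fix a good $i$. We can couple $g^a_i$ with a copy $\tilde X^a$ of $X^a$ so that
\begin{equation}\label{eq:couple}
g^a_i\le q^a_i(\tilde X^a)+1/L
\end{equation}
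with probability at least $1-\zeta$. Indeed, match the quantile $\omega$ of $g^a_i$ with the quantile $(\omega+\zeta)\bmod1$ of $q^a_i(\tilde X^a)$; then (\ref{eq:target}) gives (\ref{eq:couple}) whenever $0<\omega<1-\zeta$.

Given the bids for good $i$, the seller draws each $\tilde X^a$ independently from its conditional distribution (fix a version that is defined for every bid). If (\ref{eq:couple}) holds for all the buyers, she assigns the good as the original auction does at $(\tilde X^1,\dots,\tilde X^m)$. If it fails for exactly one buyer, he gets the good. Otherwise nobody does. When the others make their optimal choices, a buyer who bids any $g_i\in[0,1]$ thus wins with probability at least $g_i-\beta$, where $\beta:=1/L+m\zeta$.

Use this rule with probability $\alpha:=1/(1+m\beta)$, and otherwise give the good to a uniformly random buyer. The winning probability is now at least $\alpha(g_i-\beta)+(1-\alpha)/m=\alpha g_i$. Make it exactly $\alpha g_i$ by withholding the good from the winner with a suitable probability, which depends on his identity and his bid.

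\emph{The equilibrium.} Every choice now gives a buyer $\alpha$ times the payoff that it would give him if he faced his tariff alone. So the optimal single-buyer choices form an equilibrium. Its revenue is at least $\alpha\sum_a(R_a-\varepsilon\Val(X^a)-\zeta)$. This gives the required bound when $L$ is large, $\zeta$ is small, and the original auction is close enough to optimal.
\end{proof}

Theorem \ref{th:auction} is an existence result; we have not proved an analog of Theorem \ref{th:B} for several buyers. The correct dependence on $\varepsilon$ in Theorems \ref{th:A}--\ref{th:C} also remains open.

\end{document}
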